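\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\frm}{\mathfrak{m}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Calder\'on's problem at all frequencies: uniqueness for Lipschitz conductivities and a counterexample for measurable ones}
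\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L_a$ and $L_b$ be symmetric elliptic operators on a bounded Lipschitz domain whose partial Dirichlet-to-Neumann (D-t-N) operators agree for all values of the spectral parameter. Behrndt and Rohleder, and then Ouhabaz, showed that $L_a$ and $L_b$ are unitarily equivalent when their second and first order coefficients are Lipschitz. We prove that the equivalence is given by a change of variables and a gauge transformation, and we need regularity of the second order coefficients only. We then show that this last assumption cannot be dropped. In every dimension $d\ge3$ there are two real, bounded measurable, uniformly elliptic conductivities which have the same D-t-N operators on the whole boundary at all frequencies, and whose elliptic operators are not unitarily equivalent.
\end{abstract}

\section{Introduction}

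Throughout, $\Omega\subset\R^d$ is a bounded connected Lipschitz domain and $d\ge2$. Measurements are made on a non-empty relatively open set $\Gamma_1\subset\p\Omega$, and $\Gamma_0=\p\Omega\setminus\Gamma_1$. A family $a=\{a_{kj},a_k,a_0\}$ of bounded measurable functions, with $(a_{kj})$ Hermitian and uniformly positive definite and $a_0$ real, defines the expression
$$L_au=-\sum_{k,j=1}^d\p_j(a_{kj}\p_ku)+\sum_{k=1}^d\big(a_k\p_ku-\p_k(\overline{a_k}u)\big)+a_0u .$$
The partial D-t-N operator $\N_{\Gamma_1,a}(\la)$ acts on boundary values which vanish on $\Gamma_0$. It returns the conormal derivative on $\Gamma_1$ of the corresponding solution of $L_au=\la u$. We write $L_a^D$, $L_a^M$ and $L_a^\mu$ for the Dirichlet, mixed and Robin realizations of $L_a$ in $L^2(\Omega)$. The definitions are in Section \ref{sec2}.

Calder\'on's problem uses the single frequency $\la=0$. For scalar conductivities, uniqueness is due to Sylvester and Uhlmann \cite{SU} in the smooth case and to Caro and Rogers \cite{CR} in the Lipschitz case when $d\ge3$, and to Astala and P\"aiv\"arinta \cite{AP} in the measurable case when $d=2$. The recent preprint \cite{OA1} proves uniqueness up to a diffeomorphism for smooth metrics and partial data when $d\ge3$. In the negative direction, Daud\'e, Kamran and Nicoleau \cite{DKN} used the failure of unique continuation \cite{Mi} to give rough anisotropic counterexamples with partial data. Measurable scalar counterexamples with full data are constructed in \cite{OA2} for $d=3$ and in \cite{Sh} for all $d\ge3$. These counterexamples concern the frequency $\la=0$.

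When all frequencies are known, one speaks of Gel'fand's problem. For smooth coefficients it is solved by the boundary control method of Belishev and Kurylev \cite{BK} together with Tataru's unique continuation theorem \cite{Ta}; see \cite{KKL}. Anderson et al.\ \cite{AKKLT} reached metrics in the Zygmund class $C^2_*$. Honda and Lu \cite{HL}, working with interior data, recently treated Lipschitz metrics which satisfy a synthetic lower bound on the Ricci curvature. This bound prevents geodesics from branching.

Without a curvature assumption a weaker conclusion is known. Behrndt and Rohleder \cite{BR12,BR20} proved that the partial D-t-N operators determine $L_a^D$ up to unitary equivalence if $a_{kj}$ and $a_k$ are Lipschitz. Ouhabaz \cite[Theorem 1.1]{Ou} obtained the same for $L_a^M$ and $L_a^\mu$, and his theorem requires the Lipschitz condition only when $d\ge3$. Two questions remain. Are the coefficients themselves determined? Is any regularity needed when $d\ge3$? We answer both.

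\begin{theorem}\label{thm1}
Suppose that $a_{kj}$ and $b_{kj}$ are Lipschitz on $\Ob$, the other coefficients being only bounded. The following are equivalent.\\
$i)$ $\N_{\Gamma_1,a}(\la)=\N_{\Gamma_1,b}(\la)$ on a set of $\la$ which accumulates in $\rho(L_a^D)\cap\rho(L_b^D)$.\\
$ii)$ There are a bi-Lipschitz map $\Phi$ of $\Ob$ onto itself, equal to the identity on $\Gamma_1$, and a function $\theta$ with $|\theta|^2=|\det D\Phi|$, such that the unitary operator
$$Uu=\theta\cdot(u\circ\Phi)$$
satisfies $UL_a^M=L_b^MU$ and preserves the traces of functions in the form domain.

In this case the same $U$ intertwines $L_a^D$ with $L_b^D$ and $L_a^\mu$ with $L_b^\mu$ for all $\mu\in\R$, and
\begin{equation}\label{metric}
(\Re a_{kj})\circ\Phi=D\Phi\,(\Re b_{kj})\,D\Phi^T\quad\text{a.e.}
\end{equation}
If $a$ and $b$ have no lower order terms, then $\theta=1$.
\end{theorem}

In particular, a real Lipschitz conductivity matrix is determined up to a volume preserving change of variables which fixes $\Gamma_1$. For $d\ge3$, Theorem \ref{thm1} has weaker hypotheses and a stronger conclusion than the theorem of \cite{Ou}. For $d=2$ it assumes more regularity than that theorem does.

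Our second result shows that for measurable coefficients even the unitary equivalence fails.

\begin{theorem}\label{thm2}
Let $d\ge3$ and let $B$ be a ball with $\overline B\subset\Omega$. There are real symmetric, bounded measurable, uniformly elliptic matrices $a$ and $b$, equal to the identity outside $B$, such that $L_a=-\dv a\nabla$ and $L_b=-\dv b\nabla$ have the following properties for every choice of $\Gamma_1$, including $\Gamma_1=\p\Omega$.\\
$i)$ $\N_{\Gamma_1,a}(\la)=\N_{\Gamma_1,b}(\la)$ for all $\la\in\rho(L_a^D)\cap\rho(L_b^D)$.\\
$ii)$ $L_a^D$ and $L_b^D$ are not unitarily equivalent. Neither are $L_a^M$ and $L_b^M$, nor $L_a^\mu$ and $L_b^\mu$ for any $\mu\in\R$.
\end{theorem}

Our construction does not produce continuous coefficients, and we do not decide the intermediate case of H\"older continuous ones.

The proof of Theorem \ref{thm1} follows the boundary control method, in the form where one studies an algebra generated by distance functions (compare \cite{BD}). The new point is Lemma \ref{rigid}, a rigidity property of equidistant partitions in the spirit of Newman's theorem on small orbits \cite{Ne}. It replaces all use of geodesics.

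For Theorem \ref{thm2} we take two ideas from \cite{OA2}. One is to nest branching blocks which shrink to a Cantor set. The other is to multiply the conductivity by the square of a function whose source lies on that set. The blocks of \cite{OA2} imitate an electrical network at frequency zero, whereas ours imitate a metric tree exactly at all frequencies. For this, the regions which represent the edges at a branch point must have one common boundary and carry the same flux measure on it. They are lakes of Wada. Cubical constructions of such lakes occur in quasiconformal geometry \cite{DP,PW}, and coefficients are designed from prescribed level sets and flow lines in \cite{DaM}.

Section \ref{sec2} introduces the operators and the unitary $U$. Sections \ref{sec3} and \ref{sec4} prove Theorem \ref{thm1}. Sections \ref{sec5} and \ref{sec6} prove Theorem \ref{thm2} and are independent of Sections \ref{sec3} and \ref{sec4}.

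\section{The partial D-t-N operator}\label{sec2}

Let $\Tr$ be the trace operator and $V=\{u\in W^{1,2}(\Omega):\Tr u=0\text{ on }\Gamma_0\}$. Put
$$\fra(u,v)=\int_\Omega\Big(\sum_{k,j}a_{kj}\p_ku\,\overline{\p_jv}+\sum_k\big(a_k\p_ku\,\overline v+\overline{a_k}\,u\,\overline{\p_kv}\big)+a_0u\overline v\Big)dx,$$
and define $\frb$ from $b$ in the same way. The operators $L_a^D$ and $L_a^M$ are associated with $\fra$ on $W^{1,2}_0(\Omega)$ and on $V$. For $\mu\in\R$, the operator $L_a^\mu$ is associated with $\fra(u,v)-\mu(\Tr u,\Tr v)$ on $V$. All are self-adjoint with compact resolvent.

Let $\la\in\rho(L_a^D)$. Each element of $\Tr V$ is the trace of a unique $u\in V$ such that $\fra(u,g)=\la(u,g)$ for all $g\in W^{1,2}_0(\Omega)$. With this choice of $u$, the formula
\begin{equation}\label{dtn}
(\Tr u,\Tr v)\longmapsto\fra(u,v)-\la(u,v),\qquad v\in V,
\end{equation}
defines a closed sectorial form in $L^2(\Gamma_1)$ with domain $\Tr V$. It depends holomorphically on $\la$, and $\N_{\Gamma_1,a}(\la)$ is the associated operator; see \cite[Sections 2 and 4]{Ou}. Two such operators are equal exactly when their forms are.

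Consider unitary operators $U$ on $L^2(\Omega)$ such that
\begin{equation}\label{U}
UV=V,\qquad\Tr Uu=\Tr u,\qquad\frb(Uu,Uv)=\fra(u,v)\qquad(u,v\in V).
\end{equation}
Such a $U$ maps $W^{1,2}_0(\Omega)$ onto itself. It therefore intertwines the Dirichlet, mixed and Robin realizations, and the forms \eqref{dtn} of $a$ and $b$ coincide. This proves $ii)\Rightarrow i)$ in Theorem \ref{thm1}. The next lemma is a variant of the results of \cite{BR12,Ou}.

\begin{lemma}\label{unit}
Assume $i)$ of Theorem \ref{thm1}, and suppose that no eigenfunction of $L_a^M$ or $L_b^M$ has zero trace. Then there is a unitary $U$ satisfying \eqref{U}.
\end{lemma}

\begin{proof}
By holomorphy the D-t-N operators agree for all sufficiently negative $\la$. For such $\la$ and $\varphi\in L^2(\Gamma_1)$ we have $\N_{\Gamma_1,a}(\la)^{-1}\varphi=\Tr u$, where $u\in V$ solves $\fra(u,v)-\la(u,v)=(\varphi,\Tr v)$ for all $v\in V$. Let $T_{a,\nu}$ be the restriction of $\Tr$ to $\ker(L_a^M-\nu)$. Expanding $u$ in eigenfunctions gives
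$$(\N_{\Gamma_1,a}(\la)^{-1}\varphi,\varphi)=\sum_{\nu\in\sigma(L_a^M)}\frac{\|T_{a,\nu}^*\varphi\|^2}{\nu-\la}.$$
The right hand side is meromorphic in $\la$. Comparing residues we get $T_{a,\nu}T_{a,\nu}^*=T_{b,\nu}T_{b,\nu}^*$ for all $\nu\in\R$. As $T_{a,\nu}$ and $T_{b,\nu}$ are injective, there is a unitary $U_\nu$ between the two eigenspaces with $T_{b,\nu}U_\nu=T_{a,\nu}$. The direct sum $U$ of the $U_\nu$ intertwines $L_a^M$ and $L_b^M$, and hence their forms. It preserves traces because the eigenfunctions span a dense subspace of $V$.
\end{proof}

\section{Unique continuation and domains of influence}\label{sec3}

The following lemma is Tataru's theorem \cite{Ta}; see \cite{LL} for an exposition and \cite{HL} for Lipschitz metrics. We go through the known argument in order to cover our lower order terms.

\begin{lemma}\label{tat}
Let $g(x)$ be a real symmetric positive definite Lipschitz matrix, and let $B_1(x)$, $B_2(x)$, $B_0(x)$ be bounded. Suppose that $w\in W^{1,2}$ solves
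$$Pw:=-\p_t^2w+\dv_x(g\nabla_xw+B_1w)+B_2\cdot\nabla_xw+B_0w=0$$
near a point, and vanishes on one side of a smooth non-characteristic hypersurface through that point. Then $w=0$ near the point.
\end{lemma}

\begin{proof}
Take the point as origin. Write $y=(t,x)$ and $G=\operatorname{diag}(-1,g)$, and let $\nabla$ and $\dv$ act on $y$. Near $0$ we have $\ell\cdot y\le K|y|^2$ on $\supp w$, for some $K\ge0$ and some $\ell$ with $G(0)\ell\cdot\ell\ne0$. For $\gamma>0$ let
$$\phi(y)=\ell\cdot y+\gamma(\ell\cdot y)^2-(K+1)|y|^2 .$$
Then $\phi\le-|y|^2/2$ on $\supp w$ near $0$.

The operator $E=\exp(\eps\p_t^2/2\tau)$ commutes with the coefficients, and $Et=(t+\eps\tau^{-1}\p_t)E$. Put $M=I-\eps\phi''e_te_t^T$. Since $M^{-1}\phi''$ is symmetric, there is a quadratic polynomial $\tilde\phi$ with $\nabla\tilde\phi=M^{-1}\nabla\phi$, and
$Ee^{\tau\phi}\nabla=M(\nabla-\tau\nabla\tilde\phi)Ee^{\tau\phi}$. Set $\tilde G=M^TGM$, $H=\tilde G\nabla\tilde\phi$ and $S=\dv\tilde G\nabla+\tau^2H\cdot\nabla\tilde\phi$. Then $Ee^{\tau\phi}P=P_\tau Ee^{\tau\phi}$, where
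$$P_\tau v=P^0_\tau v+\dv(\tilde Bv)+O(|\nabla v|+\tau|v|),\qquad P_\tau^0=S-2\tau H\cdot\nabla,$$
and $\tilde B$ is bounded. We write $\|v\|_\tau^2=\|\nabla v\|^2+\tau^2\|v\|^2$.

Let $v$ be smooth and supported near $0$. We take $\eps$, $1/\tau$ and the neighbourhood small depending on $\gamma$, so that the constants $C_0$ and $c_0>0$ below do not depend on $\gamma$. Integration by parts, in which $\tilde G$ is differentiated only once, gives
\begin{align*}
-2\Re(Sv,H\cdot\nabla v)\ge{}&2\int\big(\tilde\phi''(\tilde G\nabla v,\tilde G\nabla\overline v)+\tau^2\tilde\phi''(H,H)|v|^2\big)\\
&+\Re(Sv,\operatorname{tr}(\tilde G\tilde\phi'')v)-C_0\|v\|_\tau^2 .
\end{align*}
Here $\tilde\phi''=2\gamma\ell\ell^T+O(1)$ and $|\ell\cdot H|$ is bounded below. Hence
$$\|P_\tau^0v\|^2\ge\|Sv\|^2+\tau\big(c_0\gamma\tau^2\|v\|^2-C_0\|v\|_\tau^2-C_\gamma\|Sv\|\|v\|\big).$$
Ellipticity in $x$ gives
\begin{equation}\label{en}
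\|v\|_\tau^2\le C_0\big(\tau^2\|v\|^2+\|\p_tv\|^2+|(Sv,v)|\big).
\end{equation}
Fix $\gamma$ large, and then $\eps$ and the neighbourhood. For large $\tau$ we obtain
\begin{equation}\label{car0}
\tau\|v\|\le C\tau^{-1/2}\|P_\tau^0v\|+C\|\p_tv\|.
\end{equation}

Now let $v\in W^{1,2}$ be supported near $0$, with $P_\tau v\in L^2$, and let $v_\delta$ be its mollification at scale $\delta/\tau$. By Friedrichs' commutator lemma, $\|P_\tau^0v_\delta\|\le\|P_\tau v\|+C_\delta\|v\|_\tau$. Also $\tau\|v-v_\delta\|\le\delta\|v\|_\tau$, and \eqref{en} holds, with another constant, for $P_\tau$ in place of $S$. We apply \eqref{car0} to $v_\delta$ and take $\delta$ small and then $\tau$ large. The result is
\begin{equation}\label{car1}
\|v\|_\tau\le C\|P_\tau v\|+C\|\p_tv\|.
\end{equation}

Let $u=\chi w$, where the cut-off $\chi$ equals $1$ near $0$ and is supported in a fixed small ball $|y|\le r$. Let $v=Ee^{\tau\phi}u$. On $|t|\ge2r$ the $W^{1,2}$ norm of $v$ is at most $Ce^{-c\tau}\|e^{\tau\phi}u\|_{W^{1,2}}$. By Plancherel's theorem, for any $\delta>0$,
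$$\|\p_tv\|\le\delta\tau\|v\|+e^{-\eps\delta^2\tau/2}\|e^{\tau\phi}u\|_{W^{1,2}}.$$
We cut $v$ off in $t$ and use \eqref{car1}. This gives, with $c>0$ independent of $\chi$,
$$\|Ee^{\tau\phi}u\|\le C\|e^{\tau\phi}Pu\|+Ce^{-c\tau}\|e^{\tau\phi}u\|_{W^{1,2}}.$$
Choose $\chi$ supported in $\{\phi<c/2\}$. Since $Pu\in L^2$ has compact support in $\{\phi<0\}$, the right hand side is $O(e^{-c'\tau})$ for some $c'>0$.

Finally let $f$ be a Schwartz function with compactly supported Fourier transform. Then $\|E^{-1}f\|$ stays bounded, so $\int e^{\tau\phi}uf=O(e^{-c'\tau})$ as $\tau\to+\infty$. This integral is the Laplace transform of the compactly supported measure $\phi_*(uf\,dy)$. By the Phragm\'en--Lindel\"of and Paley--Wiener theorems, the measure vanishes on $(-c',\infty)$. The functions $f$ are dense in $L^2$, so $u=0$ on $\{\phi>-c'\}$.
\end{proof}

Until the end of Section \ref{sec4}, $a_{kj}$ and $b_{kj}$ are Lipschitz. We add one constant to $a_0$ and $b_0$ so that $L_a^M\ge1$ and $L_b^M\ge1$. Let $\varrho_a$ be the length distance in $\Omega$ of the Riemannian metric $(\Re a_{kj})^{-1}$. It extends to $\Ob$, where it is comparable to the Euclidean distance. Put $W_a(t)=(L_a^M)^{-1/2}\sin(t(L_a^M)^{1/2})$.

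\begin{lemma}\label{infl}
Let $O\ne\emptyset$ be an open subset of $\Omega$ or a relatively open subset of $\Gamma_1$. Let $u\in L^2(\Omega)$ and $T>0$. Then $W_a(t)u$, or its trace, vanishes on $O$ for all $|t|<T$ if and only if $u=0$ a.e.\ on $\{\varrho_a(\cdot,O)<T\}$.
\end{lemma}

\begin{proof}
For a real Lipschitz function $\psi$ and $v\in V$,
$$\Re\fra(e^{-\psi}v,e^\psi v)=\fra(v,v)-\int_\Omega\sum_{k,j}(\Re a_{kj})\,\p_k\psi\,\p_j\psi\,|v|^2 .$$
This yields the Davies--Gaffney estimate $\|1_Fe^{-tL_a^M}1_{F'}\|\le e^{-\varrho_a(F,F')^2/4t}$. For a non-negative self-adjoint operator that estimate is equivalent to propagation of waves with speed at most one \cite{CS}. The ``if'' part follows.

For the converse let $w(t)=W_a(t)u$. The imaginary part of $(a_{kj})$ is antisymmetric and Lipschitz, so it contributes only a bounded first order term. Thus Lemma \ref{tat} applies with $g=(\Re a_{kj})$.

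Let $|\cdot|_0$ be a Euclidean norm which dominates the metric on a ball $|x-x_0|_0\le r$ in $\Omega$. Suppose that $w=0$ near $[t_0-r,t_0+r]\times\{x_0\}$. The level sets of $|x-x_0|_0+((t-t_0)^2+\eps^2)^{1/2}$ are non-characteristic for $x\ne x_0$. If this function took a value $\le r$ on $\supp w$, its minimum point on $\supp w$ would contradict Lemma \ref{tat}. Hence $w=0$ near $(t_0,x)$ whenever $|x-x_0|_0<r$. If $O\subset\Omega$, we repeat this in short steps along almost minimizing paths. We find that $w=0$ on $\{\varrho_a(x,O)+|t|<T\}$, and the claim follows since $u=\p_tw(0)$.

If $O\subset\Gamma_1$, take a small ball about a point of $O$. Extend $(a_{kj})$ to it as a Lipschitz Hermitian matrix, and extend $w$ and the other coefficients by zero. For $|t|<T$ the extension of $w$ is in $W^{1,2}$, because its trace vanishes on $O$. It is a weak solution, because test functions in the ball restrict to elements of $V$. We now argue as before, starting from exterior points arbitrarily close to the centre of the ball.
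\end{proof}

\section{Proof of the uniqueness result}\label{sec4}

We begin with the geometric lemma.

\begin{lemma}\label{rigid}
Let $\Ob$ be partitioned into compact classes such that $\varrho_a(\cdot,F)$ is constant on $F'$ for any two classes $F$ and $F'$. If each point of $\Gamma_1$ forms a class by itself, then so does each point of $\Ob$.
\end{lemma}

\begin{proof}
Call a point \emph{single} if it forms a class. Let $z$ be either a point of $\Gamma_1$ at which $\p\Omega$ has a tangent plane, or a point of $\Omega$ on the boundary of a ball of single points. Choose affine coordinates in which $z=0$ and the metric at $z$ is Euclidean, and dilate by a factor which tends to infinity. Then $\Ob$ converges to a half-space in the first case and to $\R^d$ in the second. The rescaled distance $\varrho$ converges locally uniformly to the Euclidean one. The single points accumulate on the whole bounding hyperplane in the first case, and on a whole half-space in the second. In both cases a point of the limit space is determined by its distances to these points. Two points of a class have the same distance to every single point. Therefore the diameters of the classes which meet a given bounded set tend to $0$ uniformly.

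Let $D$ be a closed unit ball in the interior of the limit space, centred at $z$ in the second case, and let $\eps=1/100$. For a large dilation, the classes meeting $D$ have Euclidean diameter at most $\eps$, and
$$(1+\eps)^{-1}|x-y|\le\varrho(x,y)\le(1+\eps)|x-y|\qquad(x,y\in D).$$
We claim that all points of $\frac14D$ are single.

Let $F\subset\frac12D$ be a class of diameter $r=|p-p'|>0$, with $p,p'\in F$. Let $F'$ be the class of $x=p+2(p-p')$. By assumption there is $x'\in F'$ with $\varrho(x',p')=\varrho(F,F')$. This distance is at most $\varrho(x,p)$ and at most $\varrho(x',p)$. So $|x'-p'|\le3r$ and $|x'-p'|\le(1+\eps)^2|x'-p|$, which gives
$$r^2+2(x'-p)\cdot(p-p')=|x'-p'|^2-|x'-p|^2\le r^2 .$$
Thus $(x'-p)\cdot(p-p')\le0$ and $|x-x'|\ge2r$. We have found a class of diameter at least $2r$ within distance $2r$ of $F$.

Suppose we start from a class which meets $\frac14D$ and repeat this step. The diameters at least double and stay below $\eps$, so their sum is at most $2\eps$. The classes therefore never leave $\frac12D$, and the process never stops. This is absurd, and the claim is proved.

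Let $O$ be the interior of the set of single points in $\Omega$. The first case and Rademacher's theorem show that $O\neq\emptyset$. If $O\ne\Omega$, then some ball in $O$ has a boundary point in $\Omega\setminus O$, since $\Omega$ is connected. This contradicts the second case. So $O=\Omega$, and the distances to points of $\Omega$ separate the points of $\Ob$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Assume $i)$. By Lemma \ref{infl} with $O=\Gamma_1$, no eigenfunction of $L_a^M$ or $L_b^M$ has zero trace. Lemma \ref{unit} gives a unitary $U$ satisfying \eqref{U}. We identify functions with multiplication operators and set
$$\mathcal A=\{f\in C(\Ob):UfU^*\in C(\Ob)\}.$$
This is a closed unital $*$-subalgebra of $C(\Ob)$.

We have $UW_a(t)=W_b(t)U$ and $\Tr U=\Tr$. Let $O\subset\Gamma_1$ be open and non-empty. By Lemma \ref{infl}, $U$ maps $L^2(\{\varrho_a(\cdot,O)\ge T\})$ onto $L^2(\{\varrho_b(\cdot,O)\ge T\})$ for every $T$. These are the spectral subspaces of the two distance functions, so $U\varrho_a(\cdot,O)U^*=\varrho_b(\cdot,O)$. Shrinking $O$ to a point we get
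\begin{equation}\label{bd}
U\varrho_a(\cdot,z)U^*=\varrho_b(\cdot,z)\qquad(z\in\Gamma_1).
\end{equation}
In the same way, for non-empty open sets $O,O'\subset\Omega$,
\begin{equation}\label{int}
UL^2(O)=L^2(O')\quad\Longrightarrow\quad U\varrho_a(\cdot,O)U^*=\varrho_b(\cdot,O').
\end{equation}

Partition $\Ob$ into the classes of points which $\mathcal A$ does not separate. By separability, each class $F$ is the zero set of some $f\in\mathcal A$ with $f\ge0$. For $\eps>0$ we may apply \eqref{int} to $O=\Omega\cap\{f<\eps\}$ and $O'=\Omega\cap\{UfU^*<\eps\}$. Letting $\eps\to0$ gives $\varrho_a(\cdot,F)\in\mathcal A$. By this and \eqref{bd}, Lemma \ref{rigid} applies. Hence $\mathcal A=C(\Ob)$ by the Stone--Weierstrass theorem.

The same is true with $a$ and $b$ exchanged, so $f\mapsto UfU^*$ is an automorphism of $C(\Ob)$. Thus $UfU^*=f\circ\Phi$ for a homeomorphism $\Phi$ of $\Ob$, and $\Phi(\Omega)=\Omega$ by invariance of domain. By \eqref{int}, $\varrho_a(\Phi(x),\Phi(y))=\varrho_b(x,y)$. So $\Phi$ is bi-Lipschitz, and \eqref{metric} holds wherever $\Phi$ is differentiable. By \eqref{bd}, $\Phi$ fixes each point of $\Gamma_1$. With $\theta=U1$ we have $Uf=\theta\cdot(f\circ\Phi)$ for continuous $f$. Unitarity gives $|\theta|^2=|\det D\Phi|$, and the formula extends to $L^2(\Omega)$. This proves $ii)$.

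Suppose finally that the original forms have no lower order terms. Apply \eqref{U} to Lipschitz functions $u$ which vanish near $\Gamma_0$ and equal $1$ near a given compact subset of $\Omega\cup\Gamma_1$. We see that $\theta$ is locally $W^{1,2}$ in $\Omega\cup\Gamma_1$ and has trace $1$ on $\Gamma_1$. Moreover $\frb(\theta,v)=0$ for all $v\in V$ with compact support in $\Omega\cup\Gamma_1$. So $w=\theta-1$ is a stationary solution of the wave equation with zero Cauchy data on $\Gamma_1$. The proof of Lemma \ref{infl} shows that $w=0$.
\end{proof}

\section{Lakes of Wada with a common flux}\label{sec5}

From now on $d\ge3$. Cubes are closed and parallel to the axes. The next proposition provides the block which will represent a branch point of a tree.

\begin{proposition}\label{wada}
Let $Q_1,\dots,Q_p$ be disjoint cubes in the interior of a cube $Q_0$, all with rational vertices. Let $c_0,\dots,c_p$ be positive integers. Then $\inte Q_0\setminus(Q_1\cup\dots\cup Q_p)$ is the disjoint union of a compact null set $Z$ and open sets $R_0,\dots,R_p$, called lakes, with $\p R_i=Z\cup\p Q_i$, and there exist
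\begin{itemize}
\item a Lipschitz function $s$ with $s=0$ on $Z$, $s=1$ on each $\p Q_i$ and $0<s<1$ on the lakes,
\item a bounded real vector field $X$ with $X\cdot\nabla s=1$ a.e.\ on the lakes,
\item a function $w$ on $(0,1)$ with $\inf w>0$,
\item probability measures $\nu_i^r$ on $\overline{R_i}\cap\{s=r\}$, for $0\le r\le1$,
\end{itemize}
with the following properties.\\
a) Lebesgue measure on $R_i$ equals $c_i\int_0^1\nu_i^r\,w(r)\,dr$.\\
b) If $v$ is Lipschitz, then $r\mapsto\int v\,d\nu_i^r$ is Lipschitz on $[0,1]$, with derivative $\int X\cdot\nabla v\,d\nu_i^r$ a.e.\\
c) $\nu_i^1$ is the normalized surface measure of $\p Q_i$, and $\nu_i^0$ does not depend on $i$.
\end{proposition}

\begin{proof}
Distances are taken in the maximum norm, and $E^{+t}$ is the closed $t$-neighbourhood of $E$. A \emph{box} is a product of closed intervals, possibly unbounded. No constant below depends on the level $n$.

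\medskip\noindent\emph{Step 1: digging the lakes.}
Let $k=4(p+2)$ and $\alpha_i=4(i+1)$ for $0\le i\le p$. Choose a multiple $N$ of $k$ so large that $M=3dN^{d-1}$ satisfies $c_iM\le(N/k)^d$ for all $i$. Then
$$N':=N^d-M\sum_ic_i\ge N^d/2\ge N^{d-1}.$$
Let $\ell_n=\ell_0N^{-n}$, and call the cubes of the lattice $\ell_n\Z^d$ \emph{$n$-cubes}. We construct sets $E_i^0\subset E_i^1\subset\cdots$, where $E_i^n$ is a finite union of boxes made of $n$-cubes. The $n$-cubes contained in no $E_i^n$ are the \emph{$n$-cells}. The $n$-cells inside one $(n-1)$-cell form a \emph{family}, and all the $0$-cells form one family. Put $S_i^n=\overline{E_i^{n+1}\setminus E_i^n}$. We require:
\begin{enumerate}
\item[(H1)] Two boxes of level $n$ are at distance at least $2\ell_n$, unless they belong to the same $E_i^n$ and have a common interior point.
\item[(H2)] Each family of $n$-cells is connected through facets, and for each $i$ one of its cells meets $E_i^n$.
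\item[(H3)] $S_i^n$ contains exactly $c_iM$ of the $(n+1)$-cubes of each $n$-cell.
\end{enumerate}
Start with $E_i^0=Q_i$ for $i\ge1$ and $E_0^0=\R^d\setminus\inte Q_0$, a union of $2d$ half-spaces. Then (H1) and (H2) hold for a suitable small $\ell_0$.

Suppose that level $n$ is constructed, and rescale so that $\ell_{n+1}=1$. By (H1), the boxes which meet a cell $Q$ intersect pairwise. Hence they have a common point in $Q$, and
\begin{equation}\label{star}
Q\cap E_i^n\text{ is empty or star-shaped.}
\end{equation}

Fix $i$. We give each cell $Q$ a \emph{successor}, which is an $n$-cube sharing a facet with $Q$. If $Q$ does not meet $E_i^n$, take the next cell on a shortest chain, inside its family, to a cell which does. If $Q$ meets $E_i^n$, choose an $n$-cube $e\subset E_i^n$ with $Q\cap e$ of maximal dimension, and take one step from $Q$ towards $e$. The cube reached is either $e$ or a cell whose intersection with $e$ contains $Q\cap e$ and has larger dimension. So every chain of successors enters $E_i^n$ after a bounded number of steps.

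Label the unit cubes by their lower corners in $\Z^d$. The \emph{nodes} of the $i$-th grid are the centres of the unit cubes whose coordinates are all congruent to $\alpha_i$ modulo $k$. Its \emph{edges} are the axis-parallel segments of length $k$ between nodes. The \emph{hub} of an $n$-cube is its node with the smallest coordinates. Join the hub of each cell to the hub of its successor by a segment. If the successor lies in $E_i^n$, stop the segment at depth $1/2$ inside it and call this endpoint a \emph{root}. We obtain a forest $G_i$ with one root in each component.

In a given cell, count the unit cubes which touch $E_i^n$ or have their centre on $G_i$. There are at most $2dN^{d-1}+dN\le M$ of them. Enlarge $G_i$ inside the cell one unit length at a time, going along an edge from a node of $G_i$ to a node not yet in $G_i$, and finishing each edge before starting the next. Stop when the count is $c_iM$. This value is reached because the cell has $(N/k)^d$ nodes. The resulting forest has depth bounded by an integer $\Lambda$ independent of $n$. Set
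$$E_i^{n+1}=(E_i^n)^{+1}\cup G_i^{+1/2}.$$
Then (H3) holds. The boxes of level $n+1$ are the $1$-neighbourhoods of the old boxes and the $1/2$-neighbourhoods of the \emph{pieces} of $G_i$. A piece is a segment of positive length in which $G_i$ meets an edge.

Since $d\ge3$, some coordinate is constant along both of any two edges. Therefore edges of different grids are at distance at least $4$. Two pieces of one forest share a node or are at distance at least $4$. A piece is at distance at least $7/2$ from each $n$-cube which it does not enter, and it enters an old box only if its root lies inside that box. These facts give (H1) at level $n+1$.

To check (H2), label the unit cubes of an $n$-cell by $\{0,\dots,N-1\}^d$. Call a coordinate \emph{special} if it is congruent to some $\alpha_i$. A cube centred on a grid has at least two special coordinates. From a new cell centred on a grid we can leave the grids in at most two steps through new cells. For a cube off the grids, being a new cell depends only on which coordinates equal $0$ and which equal $N-1$, and it persists when such a coordinate moves inwards. So we may raise the special coordinates by one, and then move the coordinates one after another to the value $1$. This connects every new cell to $(1,\dots,1)$. Finally, $(\alpha_i+1,\dots,\alpha_i+1)$ is a new cell which touches the cube of the $i$-th hub. This completes the induction.

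\medskip
In Steps 2--4 we fix $i$, drop it from the notation, and write $\Sigma^n=\p E^n$.

\medskip\noindent\emph{Step 2: short paths.}
We claim that, for an $n$-cell $Q$, any two points of $(S^n\cup S^{n+1})\cap\inte Q$ are joined in $S^n\cup S^{n+1}$ by a path of length at most $C\ell_n$.

Let $Q'$ be the first cell meeting $E^n$ in the chain of successors which starts with $Q$. It belongs to the family of $Q$. Every point of $S^n\cap Q$ is joined in $S^n$ to every point of $Q'\cap E^n$ by a path of length at most $C\ell_n$. For a point of $(E^n)^{+\ell_{n+1}}$ we have $Q'=Q$, and this follows from \eqref{star}. From any other point, follow the forest down to $\Sigma^n$ and come back to $Q'$ along $\Sigma^n$. This is possible by \eqref{star}, since from $Q'$ onwards consecutive cells of the chain share a point of $E^n$.

The same statement at level $n+1$ joins every point of $S^{n+1}\cap\inte Q$ to a point of $\Sigma^{n+1}\cap Q\subset S^n\cap Q$. The claim follows.

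\medskip\noindent\emph{Step 3: a flow across $S^n$.}
Again let $\ell_{n+1}=1$. For $0\le t\le1$ let $G(t)$ be the part of the forest within arc length $\Lambda t$ of the roots, and put
$$E(t)=(E^n)^{+t}\cup G(t)^{+(1+t)/4}.$$
Then $E(0)=E^n$, $E(1)=E^{n+1}$ and $E(t)^{+h/4}\subset E(t+h)$. The set $E(t)$ is a union of growing boxes, one for each old box and one for each piece which meets $G(t)$. Their facets move outwards with speeds between $1/4$ and $\Lambda+1$. So $\psi(x)=\min\{t:x\in E(t)\}$ is Lipschitz and piecewise affine on $S^n$. Almost everywhere, $\nabla\psi$ is the outer normal of a facet divided by its speed.

Two of the growing boxes which meet have a common interior point. This holds by (H1) for old boxes. In the other cases the two boxes have a node or a root in their interiors. Let $F_j^\pm$ be the set of $x\in S^n$ which lie on a facet with outer normal $\pm e_j$ of a box of $E(\psi(x))$. It follows that the closed sets $F_j^+$ and $F_j^-$ are disjoint. Only finitely many local configurations occur, up to translation, so their distance is bounded below independently of $n$.

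Choose a smooth field $\xi$, bounded together with its derivatives uniformly in $n$, such that $\xi_j=\pm1$ on $F_j^\pm$. Then $\xi\cdot\nabla\psi\ge(\Lambda+1)^{-1}$ a.e. The sets $\Sigma^n$ and $\Sigma^{n+1}$ are locally Lipschitz graphs in the direction $\xi$, and on both of them the normal component of $\xi$ equals $1$. Consequently the flow $\varphi_\vartheta$ of $\xi$ parametrizes $S^n$ by
$$(y,\vartheta)\mapsto\varphi_\vartheta(y),\qquad y\in\Sigma^n,\quad0\le\vartheta\le\Theta(y).$$
This map is locally bi-Lipschitz, and $\Theta$ is locally Lipschitz and bounded above and below, all with uniform constants. Let $dy$ be surface measure on $\Sigma^n$ and $J(y,\vartheta)=\det D\varphi_\vartheta(y)$. Since the normal components equal $1$, Lebesgue measure corresponds to $J\,dy\,d\vartheta$, and surface measure on $\Sigma^{n+1}$ corresponds to $J(y,\Theta(y))\,dy$.

\medskip\noindent\emph{Step 4: matching consecutive levels.}
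Let $\operatorname{pr}_n:S^n\to\Sigma^n$ be the projection along the flow, and let $\sigma_n$ be the image of the normalized Lebesgue measure of $S^n$. Still with $\ell_{n+1}=1$, define densities on $\Sigma^n$ by
$$\rho\,dy=|S^n|\,\sigma_n,\qquad\rho_1\,dy=|S^n|\,(\operatorname{pr}_n)_*\sigma_{n+1}.$$
Put $\rho_0=\rho$ if $n\ge1$. If $n=0$, let $\rho_0$ be the constant with the same integral as $\rho$. We have $\rho=\int_0^\Theta J\,d\vartheta$ and $|S^{n+1}|/|S^n|=N'/N^d$. By Step 3, the three densities are locally Lipschitz and bounded above and below, uniformly in $n$.

The measure $(\rho_1-\rho)\,dy$ is the sum, over the $n$-cells $Q$, of the projections to $\Sigma^n$ of
$$\Big(\frac{N^d}{N'}\,1_{S^{n+1}\cap Q}-1_{S^n\cap Q}\Big)dx,$$
where $S^{n+1}$ is projected by $\operatorname{pr}_n\circ\operatorname{pr}_{n+1}$. Each projection has bounded density, and its total mass is zero by (H3). By Step 2 it is supported in an intrinsic ball of $\Sigma^n$ of bounded radius, at bounded distance from $Q$. The facets which meet such a ball are bounded in number. They are connected through $(d-2)$-dimensional faces, because $\Sigma^n$ is a Lipschitz hypersurface. We apply the Poincar\'e inequality on their union and sum over $Q$. This gives
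$$\Big|\int_{\Sigma^n}f(\rho_1-\rho)\,dy\Big|\le C\int_{\Sigma^n}|\nabla f|\,dy$$
for all Lipschitz $f$. The same holds for $\rho_0-\rho$, since $\Sigma^0=\p Q_i$ is connected. By the Hahn--Banach theorem there are tangent fields $Y_0$ and $Y_1$, bounded uniformly in $n$, with
\begin{equation}\label{Y}
\int f(\rho_l-\rho)\,dy=\int Y_l\cdot\nabla f\,dy\qquad(l=0,1).
\end{equation}

Take a smooth $\eta$ on $[0,1]$ with $\eta=0$ on $[0,\frac12]$, $\eta(1)=1$, $\int\eta=0$ and $-\eps\le\eta\le1$. For a small $\eps$ independent of $n$, the density
$$g_t=\rho+\eta(1-t)(\rho_0-\rho)+\eta(t)(\rho_1-\rho)$$
is uniformly bounded below. It satisfies $g_0=\rho_0$, $g_1=\rho_1$, $\int_0^1g_t\,dt=\rho$ and $\int g_t\,dy=|S^n|$. Define $\vartheta(y,t)$ and $\Xi$ by
$$\int_0^{\vartheta(y,t)}J(y,\vartheta')\,d\vartheta'=\int_0^tg_{t'}(y)\,dt',\qquad\Xi(y,t)=\varphi_{\vartheta(y,t)}(y).$$
Then $\Xi:\Sigma^n\times[0,1]\to S^n$ is a homeomorphism, locally bi-Lipschitz with uniform constants, and it carries $g_t\,dy\,dt$ to Lebesgue measure. Let $\tilde\nu^t$ be the image of $g_t\,dy/|S^n|$ under $\Xi(\cdot,t)$, and define
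$$\tilde X\circ\Xi=\p_t\Xi+D_y\Xi\;\frac{\eta'(t)Y_1-\eta'(1-t)Y_0}{g_t}.$$
This field is uniformly bounded, and $\tilde X\cdot\nabla t=1$ when $t$ is regarded as a function on $S^n$. By \eqref{Y}, for Lipschitz $v$,
\begin{equation}\label{transport}
\frac{d}{dt}\int v\,d\tilde\nu^t=\int\tilde X\cdot\nabla v\,d\tilde\nu^t\quad\text{a.e.}
\end{equation}
Moreover $\tilde\nu^1=\sigma_{n+1}$. The measure $\tilde\nu^0$ is $\sigma_n$ if $n\ge1$, and the normalized surface measure if $n=0$.

\medskip\noindent\emph{Step 5: conclusion.}
We return to the original scale. Let $R_i=\bigcup_nE_i^n\setminus E_i^0$, and let $Z$ be the set of points which lie in an $n$-cell for every $n$. The $R_i$ are open and disjoint. The set $Z$ is null since $N'<N^d$, and $\p R_i=Z\cup\p Q_i$ by (H3).

On $S_i^n$ put $s=N^{-n}(1-t+t/N)$ and $\nu_i^s=\tilde\nu^t$. Let $X$ be the multiple of $\tilde X$ for which $X\cdot\nabla s=1$. As $\ell_n=\ell_0N^{-n}$, both $X$ and $\nabla s$ are bounded uniformly in $n$. Extend $s$ by $0$ on $Z$ and by $1$ on the sets $E_i^0$. It is continuous, constant on $Z$ and uniformly locally Lipschitz off $Z$, so it is Lipschitz.

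By (H3), $|S_i^n|=Cc_i(N'/N^d)^n$ with $C$ independent of $i$ and $n$. Hence a) holds, with $w$ equal to a fixed multiple of $(N'/N^{d-1})^n\ge1$ on $(N^{-n-1},N^{-n})$. By \eqref{transport} and the matching of the measures, b) holds on $(0,1]$. So $\nu_i^r$ converges weakly, as $r\to0$, to a probability measure $\nu_i^0$ on $Z$.

The mean of $\int v\,d\nu_i^r$ over $N^{-n-1}<r<N^{-n}$ is the mean of $v$ on $S_i^n$. The set $S_i^n$ has the same volume in all $n$-cells, so this mean is independent of $i$ up to an error $O(\ell_n)$. Letting $n\to\infty$ proves c).
\end{proof}

\section{Proof of the non-uniqueness result}\label{sec6}

\noindent\underline{\it A conductivity which contains trees.}

\medskip
Let $m=2^d$ and fix a rational $\kappa<1/2$ with $m\kappa^{d-1}\ge1$. In the unit cube, take the $m$ cubes of side $\kappa$ concentric with its dyadic subcubes of side $1/2$. Apply Proposition \ref{wada} with all weights equal to $1$, and call the result the \emph{standard block}.

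Next take a cube $Q_0\subset B$ whose interior contains disjoint cubes $Q_1,\dots,Q_m$ of equal side and $Q_{m+1}$ of twice that side, all with rational vertices. Apply Proposition \ref{wada} with
$$c_0=c_1=\dots=c_m=1,\qquad c_{m+1}=m.$$
For $1\le i\le m+1$ we call the open set $\Omega_i=R_i\cup Q_i$ the \emph{$i$-th arm}. Fill $Q_i$, the cube of generation $0$, with a homothetic copy of the standard block. Do the same in its $m$ inner cubes, which are of generation $1$, and continue indefinitely. The points which lie in cubes of all generations form a null Cantor set $K_i$.

Each arm is modelled on the same metric tree $\T$. An edge of length $1$ leads from the root $o$ to the vertex of generation $0$. From each vertex of generation $n$, an edge of length $\kappa^n$ leads to a branch point. From there $m$ edges of length $\kappa^n$ lead to vertices of generation $n+1$. We complete $\T$ by its set of ends $\p\T$, which carries the uniform probability measure $\omega$. Derivatives on $\T$ are taken away from $o$.

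Define $\pi_i:\R^d\to\T$ as follows. It equals $o$ outside $\Omega_i$. It maps each lake in $\Omega_i$ onto the corresponding edge, affinely in the function $s$ of that lake. It sends the boundaries of the cubes to the vertices, the copies of $Z$ to the branch points, and $K_i$ bijectively onto $\p\T$. This map is continuous and uniformly locally Lipschitz off $K_i$. Almost every line parallel to an axis misses $K_i$, so $\pi_i$ is Lipschitz.

Let $t_i$ be the distance from $o$ to $\pi_i$. On each lake of $\Omega_i$, normalize the field $X$ so that $X\cdot\nabla t_i=1$. By scaling, $X$ and $\nabla t_i$ are uniformly bounded. Define
$$A=X\otimes X+|\nabla t_i|^2I-\nabla t_i\otimes\nabla t_i\quad\text{on }\Omega_i,$$
and $A=I$ outside the arms. Then $A\nabla t_i=X$. If $\zeta=\zeta'+\alpha\nabla t_i$ with $\zeta'\perp\nabla t_i$, then
$$A\zeta\cdot\zeta=(\alpha+X\cdot\zeta')^2+|\nabla t_i|^2|\zeta'|^2 .$$
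Since $|\nabla t_i|\ge1/|X|$, the bounded symmetric matrix $A$ is uniformly elliptic.

By a) and the equality $|Q_{m+1}|=m|Q_1|$, the image under $\pi_i$ of Lebesgue measure on $\Omega_i$ is $c_i\frm$, with $\frm$ independent of $i$. The density of $\frm$ with respect to length depends only on the distance $t$ to $o$. Let $\rho(t)$ be the sum of these densities over all points at distance $t$. In generation $n$ we have $\rho\ge c\,(m\kappa^{d-1})^n$, and hence $\inf\rho>0$.

For a Lipschitz function $v$ on $\Ob$, define $P_iv$ on $\T$ by integrating $v$ against the measures $\nu^r$ of the lakes of $\Omega_i$. At an end, let $P_iv$ be the value of $v$ at the corresponding point of $K_i$. By c), $P_iv$ is well defined and continuous, and
\begin{equation}\label{root}
P_iv(o)\text{ does not depend on }i.
\end{equation}
By b), $P_iv$ is Lipschitz. If $f$ is Lipschitz on $\T$, then $P_i(f\circ\pi_i)=f$ and $A\nabla(f\circ\pi_i)=(f'\circ\pi_i)X$ on $\Omega_i$. Thus a) and b) give
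\begin{equation}\label{inter}
\begin{aligned}
\int_{\Omega_i}(f\circ\pi_i)\,\overline v\,dx&=c_i\int_\T f\,\overline{P_iv}\,d\frm,\\
\int_{\Omega_i}A\nabla(f\circ\pi_i)\cdot\nabla\overline v\,dx&=c_i\int_\T f'\,\overline{(P_iv)'}\,d\frm .
\end{aligned}
\end{equation}
It is because both identities hold that we can treat all frequencies at once.

\medskip
\noindent\underline{\it The two conductivities.}

\medskip
Let $H$ be the Lipschitz function on $\T$ equal to $\delta\int_0^t\rho(t')^{-1}dt'$ at distance $t$ from $o$, where $\delta>0$ is chosen so that $H=1/2$ on $\p\T$. For Lipschitz $f$,
\begin{equation}\label{H}
\int_\T H'f'\,d\frm=\delta\Big(\int_{\p\T}f\,d\omega-f(o)\Big).
\end{equation}
Put $\eps_i=1$ for $i\le m$ and $\eps_{m+1}=-1$, so that $\sum_{i=1}^{m+1}\eps_ic_i=0$. The functions
$$h_\pm=1\pm\sum_{i=1}^{m+1}\eps_i\,H\circ\pi_i$$
are Lipschitz, take values in $[\frac12,\frac32]$ and equal $1$ outside the arms. Moreover $\int_Bh_+^2=\int_Bh_-^2$. Let $\gamma_0=|B|/\int_Bh_\pm^2$, and let $\gamma=\gamma_0$ on $B$ and $\gamma=1$ elsewhere.

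We use the theorem of Dacorogna and Moser \cite{DM}: a positive $C^{0,\alpha}$ function on $\overline B$ with mean one, $0<\alpha<1$, is the Jacobian of a $C^{1,\alpha}$ diffeomorphism of $\overline B$ which is the identity on $\p B$. Let $\Psi_\pm$ be such maps for $\gamma_0h_\pm^2$, extended by the identity outside $B$. Define
$$a\circ\Psi_+=D\Psi_+\,A\,D\Psi_+^T,\qquad b\circ\Psi_-=D\Psi_-\,A\,D\Psi_-^T .$$
These matrices are real symmetric, bounded, uniformly elliptic and equal to $I$ outside $B$.

\begin{proof}[Proof of Theorem \ref{thm2}]
The maps $u\mapsto v=h_\pm\cdot(u\circ\Psi_\pm)$ are unitary from $L^2(\Omega)$ onto $L^2(\Omega,\gamma\,dx)$. They preserve $W^{1,2}(\Omega)$ and traces. They carry the quadratic forms $\fra$ and $\frb$ to $\frq_+$ and $\frq_-$, where
$$\frq_\pm(v)=\int_\Omega\gamma h_\pm^2\,A\nabla(v/h_\pm)\cdot\nabla(\overline v/h_\pm)\,dx .$$
It suffices to prove the theorem for these two forms in $L^2(\Omega,\gamma\,dx)$.

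Let $v$ be Lipschitz and put $f_i=P_iv$. Expanding the integrand gives
$$\frq_\pm(v)=\int_\Omega\gamma A\nabla v\cdot\nabla\overline v\,dx-\gamma_0\int_\Omega A\nabla h_\pm\cdot\nabla(|v|^2/h_\pm)\,dx .$$
We evaluate the last integral by \eqref{inter} and \eqref{H}. The terms at $o$ cancel by \eqref{root}. On $\p\T$ the operator $P_i$ is a point evaluation, so there $P_i(|v|^2/h_\pm)=|f_i|^2/(1\pm\eps_i/2)$. With $\beta_+=-2\delta/3$ and $\beta_-=2\delta$ we get
$$\frq_\pm(v)=\int_\Omega\gamma A\nabla v\cdot\nabla\overline v\,dx+\gamma_0\int_{\p\T}\Big(\beta_\pm\sum_{i\le m}|f_i|^2+m\beta_\mp|f_{m+1}|^2\Big)d\omega .$$

Set $f_*=\frac1m\sum_{i\le m}f_i$ and
$$\frt_\pm(f)=\gamma_0\int_\T|f'|^2d\frm+\gamma_0\beta_\pm\int_{\p\T}|f|^2d\omega .$$
Let $\mathfrak r(v)$ be the $\gamma A$-energy of $v$ outside the arms plus the $\gamma A$-energies of $v-f_i\circ\pi_i$ on the $\Omega_i$. By \eqref{inter},
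\begin{equation}\label{split}
\frq_\pm(v)=\mathfrak r(v)+m\,\frt_\pm(f_*)+m\,\frt_\mp(f_{m+1})+\sum_{i\le m}\frt_\pm(f_i-f_*).
\end{equation}
The integrals $\int\gamma|v|^2$ and $\int\gamma A\nabla v\cdot\nabla\overline v$ split into four terms in the same way. Define
$$\Pi v=\sum_{i\le m}(f_i-f_*)\circ\pi_i,\qquad\mathcal Sv=v-\sum_{i=1}^{m+1}\eps_i\,(f_*-f_{m+1})\circ\pi_i .$$
By \eqref{root}, the functions composed with $\pi_i$ here vanish at $o$. So each summand is Lipschitz and vanishes outside its own arm. Of the four components of $v$ which appear in \eqref{split}, $\Pi$ keeps only the last, while $\mathcal S$ exchanges the second and the third and keeps the other two.

By density, $\Pi$ extends to an orthogonal projection and $\mathcal S$ to a unitary involution of $L^2(\Omega,\gamma\,dx)$. They commute, they are bounded on $W^{1,2}(\Omega)$, and $\Tr\Pi=0$, $\Tr\mathcal S=\Tr$. For all $v\in W^{1,2}(\Omega)$, \eqref{split} gives
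\begin{gather}
\frq_\pm(v)=\frq_\pm(v-\Pi v)+\frq_\pm(\Pi v),\qquad\frq_-(\mathcal S(v-\Pi v))=\frq_+(v-\Pi v),\label{vis}\\
\frq_+(\Pi v)\le\frq_-(\Pi v).\label{hid}
\end{gather}
The inequality \eqref{hid} is strict for $v=H\circ\pi_1-H\circ\pi_2$.

$i)$ Let $\la\in\rho(L_a^D)\cap\rho(L_b^D)$, and let $v\in V$ satisfy $\frq_+(v,g)=\la(v,g)$ for all $g\in W^{1,2}_0(\Omega)$. By \eqref{vis}, $v-\Pi v$ solves the same equation and has the same trace. Hence $\Pi v=0$. Using \eqref{vis} again we find
$$\frq_-(\mathcal Sv,\mathcal Sg)-\la(\mathcal Sv,\mathcal Sg)=\frq_+(v,g)-\la(v,g)\qquad(g\in V).$$
So $\mathcal Sv$ is the solution for $\frq_-$ with the same trace, and the two forms \eqref{dtn} are equal.

$ii)$ Fix one of the boundary conditions. By \eqref{vis}, the operators associated with $\frq_\pm$ split as $L'_\pm\oplus L''_\pm$ along the kernel and the range of $\Pi$, and $L'_-=\mathcal SL'_+\mathcal S$. All these operators have compact resolvent, so multiplicities are finite. If the two direct sums were unitarily equivalent, then $L''_+$ and $L''_-$ would have the same eigenvalues with the same multiplicities. By \eqref{hid}, a first eigenfunction of $L''_-$ would then minimize the Rayleigh quotient of $L''_+$, and so be a common eigenfunction. Passing to its orthogonal complement and repeating, we would get $L''_+=L''_-$. This is impossible, because \eqref{hid} is not always an equality.
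\end{proof}

\end{document}
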